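\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Affine structures and a local-to-global theorem for finite crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a simple affine crystal is determined by the $A_1^{(1)}$ crystals on the edges of its weight polytope, and that a prescribed family of edges occurs if and only if each adjacent pair occurs in classical rank two. The crystals need not come from modules, and all affine types other than $A_{2n}^{(2)}$ are allowed. This gives one type-independent construction of a crystal $\mathsf B^{r,s}$ for every node $r$ and every $s\ge1$, including type $E_8^{(1)}$. It is the crystal of the Kirillov--Reshetikhin module whenever that module has a crystal pseudobase. We also construct simple crystals which are not tensor products of Kirillov--Reshetikhin crystals, and thereby disprove a conjecture of Bandlow, Schilling and Thi\'ery on promotion operators.
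\end{abstract}

\maketitle

\section{Introduction}

Crystal bases for Kirillov--Reshetikhin (KR) modules were predicted in~\cite{HKOTY,HKOTT}. In nonexceptional types the KR crystals $B^{r,s}$ were shown to exist in~\cite{OS} and described type by type in~\cite{FOS}. Jones and Schilling~\cite{JS} treated three nodes of $E_6^{(1)}$ by adding $0$-arrows to a classical crystal so that the result is regular. Their method needs an automorphism of the Dynkin diagram, which $E_8^{(1)}$ does not have. It raises a general question: what are the finite regular crystals of affine type, and how can one build them?

In this paper, we reduce this question to classical rank two for all crystals that are simple in the sense of Akasaka and Kashiwara~\cite{AK}. If $B$ is simple of highest weight $\lambda$, then its elements with weights in $\lambda-\Z\alpha_a$ form a crystal $E_a$ of type $A_1^{(1)}$, which we call an edge of $B$. Theorem~\ref{t:main} states that the map
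\begin{equation}\label{e:edges}
 B\longmapsto (E_1,\dots,E_n)
\end{equation}
is injective on isomorphism classes, and that a tuple lies in its image exactly when each pair of adjacent entries comes from a crystal of classical rank two. So the edges play the part that Drinfeld polynomials play for modules.

The first application is a uniform recursive construction of KR crystals (Definition~\ref{d:KR} and Theorem~\ref{t:KR}). Uniform constructions were known for $s=1$, see~\cite{LNSSS}, and Jang and Scrimshaw~\cite{JaS} recently gave one for the nodes in the orbit of $0$. They list the general case as an open problem. Earlier uniqueness theorems, such as those in~\cite{KMOY,FOS,JS}, apply to particular classical decompositions. Our construction yields a simple crystal for all $r$ and $s$, and we identify it with the crystal of any crystal pseudobase of the KR module. Such a pseudobase exists for all $r,s$ in the nonexceptional types and in types $G_2^{(1)}$, $D_4^{(3)}$ and $E_6^{(1)}$, and in further cases in the other types~\cite{KKM2,Kas02,OS,Naoi,BS,NS}. We do not prove its existence in the remaining cases.

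The second application concerns classification. Kashiwara~\cite{Kas05} conjectured that the crystals of good modules are tensor products of KR crystals. Bandlow, Schilling and Thi\'ery~\cite[Conjecture 1.4]{BST} proposed a purely combinatorial counterpart: on a tensor product of rectangular crystals of type $A_n$ with $n\ge2$, the only connected promotion operator is the canonical one, up to isomorphism. They proved this for two factors. Theorem~\ref{t:exotic} gives a counterexample for every $n\ge2$. Through~\eqref{e:edges} it produces simple crystals which are not tensor products of KR crystals in every type under consideration with $n\ge3$ (Corollary~\ref{c:exotic}).

Our proof of Theorem~\ref{t:main} attaches convex polyhedra in the alcove complex to each element of a crystal. The boundaries of these polyhedra are determined by elements with longer weights. To create new elements one has to know that certain locally convex hypersurfaces bound convex bodies, and from dimension three on this is a theorem of van Heijenoort~\cite{vH}. The use of the length of the weight goes back to Kashiwara~\cite{Kas94}. The induction resembles combinatorial Morse theory~\cite{BB} and the construction of buildings by Ronan and Tits~\cite{RT}. The counterexample adapts the marker automorphisms of symbolic dynamics~\cite{Hed} to rigged configurations.

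The paper is arranged as follows. Section~\ref{s:local} describes regular crystals in terms of the alcove complex. The main theorem is proved in Section~\ref{s:main} and applied to KR crystals in Section~\ref{s:KR}. The new promotion operator is constructed in Section~\ref{s:exotic}, and Section~\ref{s:outlook} lists some questions. Appendices~\ref{a:split} and~\ref{a:module} contain two longer proofs.

\section{Crystals on the alcove complex}\label{s:local}

In this section, we replace the arrows of a crystal by equivalence relations indexed by the points of a Euclidean space. Notation is fixed in Section~\ref{ss:not}. The relations are defined for finite types in Section~\ref{ss:models} and for affine types in Section~\ref{ss:Kcr}. Faces and edges are introduced in Section~\ref{ss:faces}.

\subsection{Regular and simple crystals}\label{ss:not}

Let $\g$ be an affine Kac--Moody algebra with index set $I=\{0,1,\dots,n\}$, where $n\ge2$ and $\g$ is not of type $A_{2n}^{(2)}$. Put $I_0=I\setminus\{0\}$. Let $\Phi$, $W_0$, $Q$ and $P$ be the root system, Weyl group, root lattice and weight lattice of the classical subalgebra, with simple roots $\alpha_a$ and fundamental weights $\varpi_a$. We identify $P$ with the classical weights of level zero, and fix an invariant inner product on $V=P\otimes\R$.

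The real roots of $\g$ are $\beta+kd_\beta\delta$ with $\beta\in\Phi$ and $k\in\Z$, where $d_\beta\in\{1,2,3\}$ depends only on the length of $\beta$. The hyperplane $\{p\in V\mid(\beta,p)+kd_\beta=0\}$ is a \emph{wall of direction} $\beta$. The walls cut $V$ into relatively open \emph{cells}. Cells of codimension $0$ and $1$ are \emph{alcoves} and \emph{panels}, and $A_0$ is the fundamental alcove. The reflections $s_H$ in the walls $H$ generate the affine Weyl group $W=W_0\ltimes T$. The translation lattice $T$ has the basis $t_a=d_{\alpha_a}\alpha_a^\vee$, and it acts trivially on weights.

A crystal is \emph{regular} if its restriction to every proper subset $J\subset I$ is a disjoint union of highest weight crystals. By~\cite[Proposition 2.4.4]{KKM1} it suffices to take $|J|=2$, which is the definition used in~\cite{JS}. The group $W$ acts on a regular crystal, with $s_i$ acting by the operator $S_i$ that reverses the $i$-strings~\cite{Kas94}. An element is \emph{extremal} if every element of its $W$-orbit is an end of each of its strings. A finite regular crystal is \emph{simple}, of dominant highest weight $\lambda$, if exactly one element has weight $\lambda$ and all extremal elements have weights in $W_0\lambda$. We use the same terms in type $A_1^{(1)}$, where regularity concerns single strings only. The \emph{norm} of an element is the length of its weight.

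For $K\subset I_0$, let $\Phi_K$, $W_K$ and $Q_K$ be the parabolic root system, its Weyl group and its root lattice. Put $\Gamma_K=W_K\ltimes T$ and
\[
 \Pi_K=(\lambda+Q_K)\cap\mathrm{conv}(W_K\lambda),\qquad \Pi=\Pi_{I_0}.
\]
If $K$ is connected, the walls with directions in $\Phi_K$ form, modulo $\Phi_K^\perp$, the arrangement of an affine algebra $\widehat\g_K$. Its type is $A_1^{(1)}$ if $|K|=1$, and one of $A_2^{(1)}$, $C_2^{(1)}$, $G_2^{(1)}$, $D_3^{(2)}$, $D_4^{(3)}$ if $|K|=2$.

\subsection{Local models}\label{ss:models}

Let $\Psi\subset\Phi$ be a root subsystem and $\nu\in P$. The \emph{model} $B_\Psi(\nu)$ is the highest weight crystal for $\Psi$ with weights in $\nu+\Z\Psi$ and extremal weights $W_\Psi\nu$. For $v\in V$, choose $w\in W_\Psi$ such that $wv$ is dominant for $\Psi$. We write $x\sim_v y$ if $wx$ and $wy$ are connected by arrows whose simple roots are orthogonal to $wv$. This does not depend on $w$. The set $B_\Psi(\nu)$ with its weights, its $W_\Psi$-action and these relations does not depend, up to isomorphism, on the choice of positive roots. We use three standard facts.
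\begin{enumerate}
\item[(M1)] Each class of $\sim_v$ is a model for $\Psi\cap v^\perp$. For small $v'$, the relation $\sim_{v+v'}$ refines $\sim_v$ and induces on each class its own relation $\sim_{v'}$.
\item[(M2)] All weights lie in $\mathrm{conv}(W_\Psi\nu)$. The elements of largest norm, which we call extremal, correspond bijectively to $W_\Psi\nu$. A reflection that fixes the weight of an element fixes the element.
\item[(M3)] For $\xi\in V$, the \emph{$\xi$-face}, consisting of the elements that maximize $(\wt(\cdot),\xi)$, contains an extremal element. It is a class of both $\sim_\xi$ and $\sim_{-\xi}$.
\end{enumerate}
For (M3), note that the $\xi$-face is a Levi component of the highest element when $\xi$ is dominant, and of the lowest element when $-\xi$ is dominant.

Let $U(y)$ be the set of $v\in V$ such that $y$ is extremal in its $\sim_v$-class. If $v$ lies in a panel of the arrangement of $\Psi$, the class is a string, and $v\in U(y)$ means that $y$ is one of its ends.

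\begin{lemma}\label{l:rank2}
Let $\Psi$ have rank two, let $\alpha\in\Psi$, and let $y\in B_\Psi(\nu)$ be nonextremal. Suppose that all panels strictly on one side of $\alpha^\perp$ lie in $U(y)$. Then the two panels in $\alpha^\perp$ define the same string through $y$, and its ends are extremal in $B_\Psi(\nu)$. In particular, neither of these two panels lies in $U(y)$. For $\beta\in\Psi\setminus\{\pm\alpha\}$, the sign ($+$, $0$ or $-$) of $(\beta,\cdot)$ is constant on the open segment between the weights of the two ends.
\end{lemma}

\begin{proof}
Let $D_1,\dots,D_m$ be the chambers on the given side, in order, and take $D_1$ as the dominant chamber. Write $D_k=s_{i_1}\cdots s_{i_{k-1}}D_1$, where $(i_1,\dots,i_m)$ is a reduced word for the longest element, and put $y_k=S_{i_{k-1}}\cdots S_{i_1}y$. After passing to the dual crystal if necessary, $\wt(y)$ lies in some $\overline D_k$. If $1<k<m$, then $y_k$ has dominant weight and is an end of both of its strings. It would be the highest element, which is excluded. By symmetry we may therefore assume $k=m$.

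Then $y_{j+1}=e_{i_j}^{\max}y_j$ for $j<m$, so $e_{i_m}^{\max}y_m$ is the highest element~\cite{Kas93}. Hence $y$ lies in the $\xi$-face, where $\xi$ belongs to the panel of $D_m$ in $\alpha^\perp$. The first claim follows from (M3). The weights of the two ends lie in the two closed chambers containing $\xi$, which gives the last claim.
\end{proof}

\subsection{Crystals with a cutoff}\label{ss:Kcr}

Fix $K\subset I_0$, and consider only the walls with directions in $\Phi_K$ and the cells they define. For $p\in V$, let $\Phi_p$ be the set of directions of the walls through $p$, and let $W_p$ be the group generated by the reflections in these walls. We say that $p'$ is \emph{near} $p$ if $p$ lies in the closure of the cell of $p'$. The superscript $\ge c$ denotes the elements of norm at least $c$.

\begin{definition}\label{d:K}
A \emph{$K$-crystal with cutoff $c$} is a finite set $X$ with a weight map $X\to P$, an action of $\Gamma_K$, and equivalence relations $\sim_p$ for $p\in V$, satisfying the following conditions.
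\begin{enumerate}
\item The weight map is equivariant, and $x\sim_p y$ implies $\gamma x\sim_{\gamma p}\gamma y$ for $\gamma\in\Gamma_K$.
\item Each class $[x]_p$ is $W_p$-stable and has a $W_p$-equivariant, weight-preserving bijection onto some $B_{\Phi_p}(\nu)^{\ge c}$. For $p'$ near $p$, the relation $\sim_{p'}$ refines $\sim_p$ and corresponds under this bijection to $\sim_{p'-p}$.
\end{enumerate}
When no cutoff is mentioned, it is $0$.
\end{definition}

By (2), the relation $\sim_p$ depends only on the cell of $p$. An $I_0$-crystal is the same thing as a finite regular crystal. Indeed, given the latter and $p\in\overline A_0$, let $J$ index the walls of $A_0$ through $p$. Take the $J$-components as the classes of $\sim_p$, and extend by (1). Conversely, the classes at the $i$th panel of $A_0$ are the $i$-strings, and (2) gives regularity. In the same way, a $K$-crystal with $K$ connected gives a regular crystal of type $\widehat\g_K$.

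For $x\in X$, let $U(x)$ be the set of points $p$ such that $x$ is extremal in $[x]_p$. This is an open union of cells. Its connected components are the \emph{regions} of $x$. We use the same word for elements of models.

\begin{lemma}\label{l:convex}
In a $K$-crystal with cutoff, and in a model, the following hold.
\begin{enumerate}
\item If all panels near $p$ lie in $U(x)$, then $p\in U(x)$.
\item Every region is an open convex polyhedron bounded by walls.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose positive roots in $\Phi_p$ for which $\wt(x)$ is dominant. Then $x$ is the highest element of $[x]_p$.

Call a gallery open if all panels that it crosses lie in $U(x)$. Two alcoves lie in the same region exactly when an open gallery joins them. If an open gallery goes halfway around a cell of codimension two, then this cell lies in $U(x)$ by Lemma~\ref{l:rank2}. So braid moves preserve open galleries. By Tits' solution of the word problem, all minimal galleries between two alcoves of a region are open. The alcoves of a region thus form a convex set of alcoves, and such a set is an intersection of half-spaces bounded by walls~\cite[Chapters 2 and 3]{AB}. All panels between these alcoves lie in $U(x)$, so by (1) the region is the interior of this intersection.
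\end{proof}

We call $x$ \emph{extremal} if $U(x)=V$. By Lemma~\ref{l:convex}(1), this agrees with Section~\ref{ss:not}. We call $X$ \emph{simple} of highest weight $\lambda$ if the weight map takes its extremal elements bijectively onto $W_K\lambda$.

\begin{lemma}\label{l:rigid}
The weights of a simple $K$-crystal with cutoff lie in $\Pi_K$. Between two such crystals, or between two sets $B_\Psi(\nu)^{\ge c}$, there is at most one bijection preserving the weights and the relations.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:convex}(1), a nonextremal element lies in a string whose ends have larger norm. It is determined within this string by its weight. Both claims follow by downward induction on the norm.
\end{proof}

\subsection{Faces and edges}\label{ss:faces}

\begin{lemma}\label{l:face}
Let $K\subset K'$, and let $X$ be a $K'$-crystal with cutoff $c$ and weights in $\Pi_{K'}$. Then the \emph{face}
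\[
 X^K=\{x\in X\mid \wt(x)\in\lambda+Q_K\},
\]
with the restricted relations, is a $K$-crystal with cutoff $c$. For $x\in X^K$, the set $U(x)$ is the same in $X$ and in $X^K$. If $X$ is simple, so is $X^K$.
\end{lemma}

\begin{proof}
Choose $\xi$ with $(\alpha_a,\xi)=0$ for $a\in K$ and $(\alpha_a,\xi)>0$ otherwise. Let $F$ be the $\xi$-face of a model $B_\Psi(\nu)$. A class that meets $F$ meets it in its own $\xi$-face. By (M1) and (M3), the restriction of $\sim_{v+t\xi}$ to $F$ is therefore locally constant in $t\in\R$, and hence constant. Letting $t\to\infty$, we see that $F$ with the restricted relations is a model for $\Psi\cap\xi^\perp$. Since the $\xi$-face of any class contains an extremal element of the class, $U(y)$ is the same in $F$ and in $B_\Psi(\nu)$. Apply this to the models of the classes $[x]_p$ with $x\in X^K$. Finally, $W_{K'}\lambda\cap(\lambda+Q_K)=W_K\lambda$.
\end{proof}

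\begin{definition}
The \emph{edges} of a simple crystal $B$ are the simple crystals $E_a(B)=B^{\{a\}}$ of type $A_1^{(1)}$, for $a\in I_0$.
\end{definition}

In terms of arrows, the two lowering operators of $E_a(B)$ are $f_a$ and $wf_iw^{-1}$, for any $w\in W$ and $i\in I$ with $w\alpha_i=d_{\alpha_a}\delta-\alpha_a$.

\begin{remark}\label{r:tensor}
Tensor products of simple crystals are simple~\cite{AK}, and $E_a(B\otimes B')=E_a(B)\otimes E_a(B')$. To see this, choose $w$ so that a gallery from $A_0$ to $wA_0$ crosses no wall of direction $\alpha_a$. At each crossing, the elements of the two edges are either all at the top or all at the bottom of their strings. So $w^{-1}$ acts on $E_a(B)\otimes E_a(B')$ factor by factor.
\end{remark}

\section{Affine structures with prescribed edges}\label{s:main}

Our main result is the following.

\begin{theorem}\label{t:main}
Let $(E_a)_{a\in I_0}$ be simple crystals of type $A_1^{(1)}$.
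\begin{enumerate}
\item Up to isomorphism, at most one simple crystal of type $\g$ has the edges $E_a$.
\item Such a crystal exists if and only if, for every pair $K=\{a,b\}$ of adjacent nodes in $I_0$, some simple crystal of type $\widehat\g_K$ has the edges $E_a$ and $E_b$.
\end{enumerate}
\end{theorem}

We prove it in Section~\ref{ss:proof} by lowering the cutoff one step at a time. The data for one step are described in Section~\ref{ss:bdry}, and the step is carried out in Section~\ref{ss:fill}.

\subsection{Boundary hypersurfaces}\label{ss:bdry}

Let $X$ be a simple $K$-crystal of highest weight $\lambda$ with cutoff $c$, and let $c'$ be the largest norm below $c$ that occurs in $\Pi_K$. For $p\in V$, let $\widehat X_p$ be the disjoint union of the full models of the classes of $\sim_p$. By Lemma~\ref{l:rigid} this set is canonical. So $\Gamma_K$ acts on $\bigsqcup_p\widehat X_p$, with $W_p$ acting on $\widehat X_p$ in the usual way, and $\widehat X_{p'}\subset\widehat X_p$ for $p'$ near $p$.

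An element $y\in\widehat X_p$ of norm $c'$ is a \emph{gap} at $p$. It is not extremal in its model. For $p'$ near $p$, it is a gap at $p'$ if and only if $p'-p\notin U(y)$.

\begin{definition}
For a weight $\mu$ of norm $c'$, let $\Sigma_\mu(X)$ be the set of triples $(p,y,C)$, where $y$ is a gap at $p$ of weight $\mu$ and $C$ is a region of $y$ in its model. Put $\pi(p,y,C)=p$ and $\Sigma(X)=\bigsqcup_\mu\Sigma_\mu(X)$.
\end{definition}

By Lemma~\ref{l:convex}, $C$ is an open convex cone. For $p'$ near $p$ with $p'-p\in\partial C$, the open tangent cone $C'$ of $C$ at $p'-p$ is a region of $y$ in its model at $p'$, by (M1). We take these triples $(p',y,C')$ as a chart around $(p,y,C)$. The part of $\Sigma_\mu(X)$ over the points near $p$ is the disjoint union of the finitely many charts centered over $p$. So $\Sigma_\mu(X)$ is a manifold and $\pi$ is proper. In other words, $\Sigma_\mu(X)$ is a complete, locally convex hypersurface immersed in $V$. The proof of Lemma~\ref{l:face} shows that
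\begin{equation}\label{e:face}
 \Sigma_\mu(X)=\Sigma_\mu(X^{K_1})\qquad\text{for $K_1\subset K$ and $\mu\in\Pi_{K_1}$.}
\end{equation}

For dominant $\mu\in\Pi$, let $K(\mu)$ be the set of $a\in I_0$ such that $\alpha_a$ occurs in $\lambda-\mu$. The next lemma is proved in Appendix~\ref{a:split}.

\begin{lemma}\label{l:split}
Let $K=I_0$, and let $\Sigma$ be a connected component of $\Sigma_\mu(X)$. There is a subspace $L\subset V$ such that $\Sigma=\Sigma_0\times L$, where $\Sigma_0$ is a locally convex hypersurface immersed in $L^\perp$ with at least one cone that contains no line. If $\mu$ is dominant, then $\dim L^\perp\ge|K(\mu)|$.
\end{lemma}

\subsection{Fillings}\label{ss:fill}

\begin{definition}
A \emph{filling} is a $\Gamma_K$-invariant partition of $\Sigma(X)$ into \emph{blocks} with the following properties.
\begin{enumerate}
\item[(F1)] Each block is a union of components of one $\Sigma_\mu(X)$. It is mapped bijectively by $\pi$ onto the boundary of an open convex polyhedron $R$, and its cones $C$ are the tangent cones of $R$.
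\item[(F2)] If a wall $H$ meets $R$ and $s_H\mu=\mu$, then $s_H$ preserves the block.
\item[(F3)] Each point of $V$ lies in the polyhedra of only finitely many blocks.
\end{enumerate}
An \emph{extension} of $X$ is a simple $K$-crystal $X'$ with cutoff $c'$ such that $(X')^{\ge c}=X$.
\end{definition}

\begin{proposition}\label{p:fill}
Extensions of $X$, up to isomorphism, correspond bijectively to fillings.
\end{proposition}

\begin{proof}
Let $X'$ be an extension. The gaps at $p$ are the elements $x\in X'\setminus X$ with $p\notin U(x)$. For $x\in X'\setminus X$ and a region $R$ of $x$, form a block from the triples $(p,x,C)$, where $p\in\partial R$ and $C$ is the tangent cone of $R$ at $p$. It is nonempty because $X'$ is simple. Every triple lies in exactly one block, and (F1) and (F3) are clear. In (F2), the reflection fixes $x$ by (M2). It maps $R$ to a region of $x$ that meets $R$, and hence to $R$.

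Conversely, take a filling. Let $N_p$ be the finite set consisting of the gaps at $p$ and the blocks whose polyhedra contain $p$. For $p'$ near $p$, define $N_p\to N_{p'}$ as follows. A block is sent to itself, and so is a gap that is still a gap at $p'$. For any other gap $y$, the vector $p'-p$ lies in a region $C$ of $y$, and we send $y$ to the block of $(p,y,C)$. By (F1), the blocks obtained in this last way are those with $p'\in R$ and $p\in\partial R$, each exactly once. So the map is a bijection. These bijections are compatible with composition, since each chart lies in one block. They form a locally constant sheaf of sets on $V$, which is constant because $V$ is simply connected.

Let $N$ be its set of sections, with the induced action of $\Gamma_K$, and put $X'=X\sqcup N$. To define $\sim_p$, identify $N$ with $N_p$. Add each gap to the class in whose model it lies, and let the $W_p$-orbits of blocks be new classes. We check Definition~\ref{d:K}(2).

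The stabilizer of a weight $\mu$ in $W_p$ is generated by reflections. By (F2), a new class is therefore a copy of $W_p\mu=B_{\Phi_p}(\mu)^{\ge c'}$. At a nearby point $p'$ it splits into $W_{p'}$-orbits, as it should. An enlarged class is a copy of some $B_{\Phi_p}(\nu)^{\ge c'}$. Consider a $\sim_{p'-p}$-class in it. If this class meets $X$, it is an enlarged class at $p'$. Otherwise it is a $W_{p'}$-orbit of gaps which become blocks at $p'$, and so it is a new class at $p'$. Thus $X'$ is a $K$-crystal with cutoff $c'$.

The regions of $x\in N$ are the polyhedra of the blocks which occur as values of the section $x$. None of them is $V$, so $X'$ is simple, and its filling is the given one. Finally, suppose that the filling came from an extension. An element of norm $c'$ of that extension defines a section, whose value at $p$ is either the element itself or the block of its region containing $p$. This identifies the extension with $X\sqcup N$.
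\end{proof}

\subsection{Proof of the main theorem}\label{ss:proof}

Recall that the boundary of an open convex polyhedron is connected unless the polyhedron is a \emph{slab}, that is, the set between two parallel hyperplanes. The edges determine the highest weight $\lambda$. The only simple crystal with cutoff $\|\lambda\|$ is $W_0\lambda$, with the $W_p$-orbits as classes. Both inductions start there.

\begin{proof}[Proof of Theorem~\ref{t:main}(1)]
Suppose that two simple crystals with the same edges agree down to the cutoff $c$, with common part $X$. By Lemma~\ref{l:rigid}, this identification agrees with the given one on the edges. We compare the two fillings of $\Sigma(X)$, and by invariance it suffices to consider dominant $\mu$. If $|K(\mu)|\ge2$, then Lemma~\ref{l:split} excludes slabs, so the blocks are the connected components. If $K(\mu)=\{a\}$, then the blocks are those of $E_a$, by Lemma~\ref{l:face} and~\eqref{e:face}. So the fillings agree, and Proposition~\ref{p:fill} lowers the cutoff.
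\end{proof}

For existence we use van Heijenoort's theorem~\cite{vH}: a complete, connected, locally convex hypersurface immersed in $\R^d$ with $d\ge3$, which is strictly convex at some point, is embedded as the boundary of a possibly unbounded convex body.

\begin{proof}[Proof of Theorem~\ref{t:main}(2)]
The condition is necessary by Lemma~\ref{l:face}. Assume that it holds.

\emph{The faces of rank at most two.} For $1\le|K|\le2$ we first construct a simple $K$-crystal $E_K$ of highest weight $\lambda$ with the prescribed edges. For connected $K$, the given crystal of type $\widehat\g_K$ supplies the set, the weights and the relations. For two nonadjacent nodes we take the product $E_a\times E_b$. It remains to define the action of $T$. By Lemma~\ref{l:rigid}, it is enough to find for each $t\in T$ a weight-preserving bijection that carries $\sim_p$ to $\sim_{p+t}$ for all $p$.

On $E_a$, the translation $t_b$ acts as the identity if $\alpha_b\perp\alpha_a$. Otherwise it acts through the affine Weyl group of $\widehat\g_{\{a,b\}}$. This settles the edges and their products. For an adjacent pair $K$, translating the relations by $t$ gives another simple crystal of type $\widehat\g_K$. Its edges are isomorphic to the original ones, so part (1) for $\widehat\g_K$ provides the bijection.

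Now let $X$ be a simple $I_0$-crystal with cutoff $c$ such that $X^K\cong E_K^{\ge c}$ whenever $1\le|K|\le2$. To define a filling, it suffices to partition $\Sigma_\mu(X)$ for each dominant $\mu$, invariantly under the stabilizer of $\mu$ in $W$.

\emph{The case $|K(\mu)|\le2$.} Put $K=K(\mu)$. By~\eqref{e:face} we can use the blocks of $E_K$. They satisfy (F1) and (F3), they are permuted by the stabilizer of $\mu$ in $\Gamma_K$, and they satisfy (F2) for directions in $\Phi_K$. If $a\notin K$ and $(\alpha_a,\mu)=0$, then $\alpha_a$ is orthogonal to both $\lambda$ and $\Phi_K$. Hence every root $\beta\notin\Phi_K$ orthogonal to $\mu$ is orthogonal to $\lambda+Q_K$. A reflection of direction $\beta$ fixes $X^K$ pointwise by (M2), and it moves each point of $V$ parallel to $\Phi_K^\perp$. So it preserves every component of $\Sigma_\mu(X^K)$. This gives the rest of the invariance and of (F2).

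\emph{The case $|K(\mu)|\ge3$.} We take the components as blocks. For a component $\Sigma=\Sigma_0\times L$, Lemma~\ref{l:split} and van Heijenoort's theorem give (F1), with $R=R_0\times L$ and $\dim R_0\ge3$, where $R_0$ contains no line.

Let $H$ be as in (F2). Since $R$ contains no hyperplane, $H$ meets $\partial R$ in a point $p$. Let $(p,y,C)$ be the point of $\Sigma$ over $p$. Then $s_H$ fixes $y$ by (M2), and it fixes $C$ because $C$ meets $H-p$. So $s_H$ preserves $\Sigma$.

For (F3), note that $\Sigma_\mu(X)/T$ is compact. So there are finitely many $T$-orbits of components, and the stabilizer $T_\Sigma$ acts cocompactly on $\Sigma$. As $T_\Sigma\subset L$, it is a lattice in $L$, and $R_0$ is bounded. Hence only finitely many translates of $\Sigma$ have a polyhedron containing a given point.

Proposition~\ref{p:fill} now gives an extension $X'$. Let $1\le|K|\le2$. Every weight in $\Pi_K$ is $W_K$-conjugate to a dominant weight $\mu$ with $K(\mu)\subset K$, and the $K(\mu)$-face of $E_K$ is $E_{K(\mu)}$. So $(X')^K$ and $E_K^{\ge c'}$ have the same filling, and are isomorphic. The induction continues until the cutoff is the smallest norm in $\Pi$. At that stage no model is truncated, and we have the required crystal.
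\end{proof}

\section{Kirillov--Reshetikhin crystals}\label{s:KR}

In this section, we apply Theorem~\ref{t:main} to the smallest possible edges. Let $B^s$ be the crystal of type $A_1^{(1)}$ which consists of one $1$-string with $s+1$ elements, with $f_0=e_1$. The regions of its nonextremal elements are the slabs between consecutive walls. For $E_r=B^s$ and $E_a=B^0$ when $a\ne r$, the proof above becomes the following rule.

\begin{definition}\label{d:KR}
Let $r\in I_0$, $s\ge1$ and $\lambda=s\varpi_r$. Start from $X=W_0\lambda$. Make each component of $\Sigma(X)$ a block, except that a component lying over a single wall is paired with the component of the same weight which faces it from the next parallel wall. Extend $X$ by Proposition~\ref{p:fill}, and repeat until $\Pi$ is exhausted. Denote the result by $\mathsf B^{r,s}$.
\end{definition}

At each step there is one new element for every block whose polyhedron $R$ contains $A_0$. If the $i$th panel of $A_0$ lies in $\partial R$, the element fills a gap in an existing $i$-string. Otherwise it is an end of a new $i$-string.

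Let $W^{r,s}$ be the KR module. A crystal pseudobase is a crystal base up to signs~\cite{KKM2}, and its crystal is obtained by forgetting the signs.

\begin{theorem}\label{t:KR}
Let $r\in I_0$ and $s\ge1$.
\begin{enumerate}
\item Each step of Definition~\ref{d:KR} produces a filling. The result $\mathsf B^{r,s}$ is the unique simple crystal of highest weight $s\varpi_r$ in which the weights $s\varpi_r-k\alpha_r$, for $0\le k\le s$, have multiplicity one.
\item If $W^{r,s}$ has a crystal pseudobase, then its crystal is isomorphic to $\mathsf B^{r,s}$.
\end{enumerate}
\end{theorem}

\begin{example}
Let $\g$ be untwisted of type $D$ or $E$, let $r$ be the adjoint node, and let $s=1$. We start from $X=\Phi$, and only the weight $0$ is missing. The polyhedra are the open stars of the vertices of the alcove complex. Since $A_0$ has $n+1$ vertices, we obtain $n+1$ elements of weight $0$. This recovers the affine structure on $B(\theta)\oplus B(0)$ of~\cite{BFKL}, including its trivial summand.
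\end{example}

The link with modules is the following statement, proved in Appendix~\ref{a:module}.

\begin{proposition}\label{p:module}
The crystal of any crystal pseudobase of $W^{r,s}$ is simple. Its edges are $B^s$ at $r$ and $B^0$ at all other nodes.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:KR}]
A simple crystal of highest weight $s\varpi_r$ satisfies the multiplicity condition exactly when it has the edges listed in Proposition~\ref{p:module}. All KR modules of types $A_2^{(1)}$, $C_2^{(1)}$ and $D_3^{(2)}$ have crystal pseudobases by~\cite{KKM2,OS}, and those of types $G_2^{(1)}$ and $D_4^{(3)}$ by~\cite{Naoi}. So Proposition~\ref{p:module} verifies the condition of Theorem~\ref{t:main}(2) for the pairs containing $r$. For the other pairs we use the crystal with one element. Hence the crystal exists and is unique. By Lemma~\ref{l:split} and the proof of Theorem~\ref{t:main}(1), its fillings are those of Definition~\ref{d:KR}. Part (2) follows from Proposition~\ref{p:module} and uniqueness.
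\end{proof}

\section{A new promotion operator}\label{s:exotic}

In this section, $\g$ is of type $A_n^{(1)}$, except in Corollary~\ref{c:exotic}. Let $B=(B^{1,1})^{\otimes N}$ be the set of words of length $N$ in the letters $1,\dots,n+1$. We bracket each $i$ with a later $i+1$; reversing the words gives the convention of~\cite{JS,BST}.

A \emph{promotion operator}~\cite{BST} is a map $\pr'\colon B\to B$ which shifts the content cyclically, satisfies $(\pr')^{n+1}=\mathrm{id}$, and intertwines $e_i,f_i$ with $e_{i+1},f_{i+1}$ for $1\le i<n$. It defines an affine crystal by $f_0=(\pr')^{-1}f_1\,\pr'$. The canonical promotion $\pr$ adds $1$ to every letter modulo $n+1$.

\begin{theorem}\label{t:exotic}
Let $n\ge2$ and $N\ge12n+32$. There is a promotion operator on $B$ whose affine crystal is regular, connected and simple, and is not isomorphic to any tensor product of KR crystals. In particular, \cite[Conjecture 1.4]{BST} is false for every $n\ge2$.
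\end{theorem}

Before the proof, we record what this means for other types.

\begin{corollary}\label{c:exotic}
Let $\g$ be as in Section~\ref{ss:not}, with $n\ge3$. There are infinitely many simple crystals of type $\g$ which are not tensor products of crystals $\mathsf B^{r,s}$.
\end{corollary}

\begin{proof}
The crystal $B'$ of Theorem~\ref{t:exotic} in type $A_2^{(1)}$ has edges $E$ and $B^0$, for some $E$. Choose a node $r$ of the classical diagram of $\g$ all of whose bonds are simple. By Theorem~\ref{t:main}(2), there is a simple crystal of highest weight $N\varpi_r$ with edge $E$ at $r$. If it were a tensor product of crystals $\mathsf B^{r,s_j}$, then $E\cong\bigotimes_jB^{s_j}$ by Remark~\ref{r:tensor}. Theorem~\ref{t:main}(1) would give $B'\cong\bigotimes_jB^{1,s_j}$, a contradiction.
\end{proof}

\subsection{Rigged configurations and tapes}

We write the elements of $B^{1,\ell}$ as weakly decreasing words, called rows. The classical components of $B^{1,\ell_1}\otimes\dots\otimes B^{1,\ell_m}$ are in bijection with rigged configurations. Such a configuration consists of partitions $\nu^{(1)},\dots,\nu^{(n)}$, whose sizes encode the highest weight $\eta$ by $|\nu^{(a)}|=\eta_{a+1}+\dots+\eta_{n+1}$, and whose vacancy numbers
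\[
 \mathsf p^{(a)}_k=\delta_{a1}\sum_j\min(k,\ell_j)+Q_k(\nu^{(a-1)})-2Q_k(\nu^{(a)})+Q_k(\nu^{(a+1)})
\]
are all nonnegative. Here $Q_k$ counts the boxes in the first $k$ columns, and $\nu^{(0)}=\nu^{(n+1)}=\emptyset$. Each part of size $k$ of $\nu^{(a)}$ has an integer rigging between $0$ and $\mathsf p_k^{(a)}$, and the riggings of equal parts are unordered. The part is \emph{singular} if its rigging is $\mathsf p_k^{(a)}$. We need the following properties of the bijection~\cite{KSS}; see~\cite{Sch} for an account in the language of crystals.
\begin{enumerate}
\item[(R1)] The combinatorial $R$-matrix does not change the rigged configuration.
\item[(R2)] Splitting the last letter off the last row does not change the partitions or the riggings.
\item[(R3)] Deleting a last factor $B^{1,1}$ has the following effect. Select a smallest singular part of $\nu^{(1)}$, then a smallest singular part of $\nu^{(2)}$ which is at least as large, and so on for as long as possible. Decrease the selected parts by one and make them singular. Keep all other riggings.
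\item[(R4)] Reversing the word and complementing its letters replaces each rigging $j$ by $\mathsf p_k^{(a)}-j$.
\end{enumerate}

Call the parts of size one of $\nu^{(1)}$ \emph{short}. Put $\mathsf p=\mathsf p^{(1)}_1$, and let $m_j$ be the number of short parts with rigging $j$. The \emph{tape} of an element $z$ is the binary word
\[
 t(z)=1^{m_0}\,0\,1^{m_1}\,0\cdots0\,1^{m_{\mathsf p}}
\]
attached to its classical component. If $N$ of the factors are single letters, then $2\mathsf p^{(1)}_1-\mathsf p^{(1)}_2\ge N-2\sum_jm_j$. Hence the tape has length at least $N/2$.

We call $\tilde z$ a \emph{variant} of $z$ if their rigged configurations differ only in the riggings of short parts, and if they correspond under the isomorphism of their classical components. There is one variant for each rearrangement of the tape. Passing to it commutes with the classical crystal operators, and with the $R$-matrix by (R1).

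\begin{lemma}\label{l:delete}
Let $z$ have a nonempty tape, and let $z^-$ be obtained by deleting its last factor.
\begin{enumerate}
\item The tape $t(z^-)$ is obtained from $t(z)$ by replacing the last symbol by a word $b$ of length at most two. If the deleted factor is a letter, then $b$ has length at most one.
\item If $\tilde z$ is a variant of $z$ whose tape has the same last symbol, then $\tilde z$ has the same last factor and the same word $b$, and $\tilde z^-$ is a variant of $z^-$.
\end{enumerate}
The mirror statements hold for the first factor and the first symbol.
\end{lemma}

\begin{proof}
Suppose first that the factor is a letter. If the tape ends in $1$, then (R3) removes a singular short part, and $\mathsf p$ increases by $0$ or $1$. If the tape ends in $0$, then no short part is selected, $\mathsf p$ decreases by $1$, and at most one singular short part is created. This proves (1) for a letter.

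Now let the factor be a row of length $\ell\ge2$. Splitting off a letter increases $\mathsf p_k^{(1)}$ by $1$ for all $k<\ell$. This appends $0$ to the tape and leaves no singular part of size less than $\ell$ in $\nu^{(1)}$. Deleting the letter removes this $0$, and it can append a $1$ only if $\ell=2$. So when the row has been shortened to one letter, the tape is $t(z)$ or $t(z)1$. This proves (1).

The procedure consults only the last symbol of $t(z)$, so it makes the same changes for $\tilde z$. In particular, $z^-$ and $\tilde z^-$ lie in isomorphic components. The tensor product of a highest weight crystal with $B^{1,\ell}$ is multiplicity free, so the isomorphism taking $z$ to $\tilde z$ is the identity on the last factor. This proves (2). The mirror statements follow from (R4), which reverses the tape.
\end{proof}

Applying Lemma~\ref{l:delete} one letter at a time gives two facts about words.
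\begin{enumerate}
\item[(T1)] Variants whose tapes agree in the first $k$ symbols agree in the first $k$ letters.
\item[(T2)] If a word begins with $k$ letters $1$, then its tape begins with $0^{k-1}$.
\end{enumerate}
For (T2), the tape of this prefix is $0^k$, and deleting the later letters can have altered only its last symbol. The next lemma says that promotion changes the tape only near its two ends.

\begin{lemma}\label{l:transport}
For each $w\in B$ there is a number $\kappa(w)\in\{-1,0,1\}$ with the following properties. The segment of $t(w)$ in positions $2,\dots,|t(w)|-2$ reappears in $t(\pr\,w)$, shifted by $\kappa(w)$. If $\tilde w$ is a variant obtained by rearranging this segment, then $\pr\,\tilde w$ is the variant of $\pr\,w$ obtained by the same rearrangement, and $\kappa(\tilde w)=\kappa(w)$.
\end{lemma}

\begin{proof}
Under the $R$-matrix $B^{1,\ell}\otimes B^{1,1}\to B^{1,1}\otimes B^{1,\ell}$, the row absorbs the incoming letter. It emits its largest smaller letter, or its largest letter if it has no smaller one~\cite{NY}. Let $u$ be the row containing each letter $N$ times. Moving $u$ through $N$ letters lowers each of them by $1$ modulo $n+1$. So $u\otimes\pr\,w$ is sent to $w\otimes u'$ for some row $u'$.

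By (R1) these two elements have the same tape. Write it as $x\tau y$, where $x$ and $y$ are single symbols. By Lemma~\ref{l:delete}(1),
\[
 t(w)=x\tau b,\qquad t(\pr\,w)=a\tau y,\qquad |a|,|b|\le2.
\]
Put $\kappa(w)=|a|-1$. Rearranging $\tau$ gives variants of $u\otimes\pr\,w$ and $w\otimes u'$ which are again related by the $R$-matrix. By Lemma~\ref{l:delete}(2) they have the form $u\otimes\tilde v$ and $\tilde w\otimes u'$, where $\tilde v$ and $\tilde w$ are the corresponding variants of $\pr\,w$ and $w$, with the same $a$ and $b$. Since the first row is still $u$, we have $\tilde v=\pr\,\tilde w$.
\end{proof}

\subsection{Markers}

Put $M=2n+4$ and $h_0=4n+10$. A word $w$ has a \emph{marker} at $h$ if positions $h-M-1,\dots,h+1$ of its tape read
\[
 1\,0^M\,1\,0\qquad\text{or}\qquad 1\,0^M\,0\,1.
\]
In this case $\theta_hw$ denotes the variant in which the two patterns are exchanged. Two markers of one word are more than $M$ apart, since otherwise the first symbol of the later one would lie among the zeros of the earlier one. Our bound on $N$ and Lemma~\ref{l:transport} give the following for $|h-h_0|\le2n+3$: the word $w$ has a marker at $h$ if and only if $\pr\,w$ has one at $h+\kappa(w)$, and then
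\begin{equation}\label{e:marker}
 \pr\,\theta_hw=\theta_{h+\kappa(w)}\,\pr\,w,\qquad \kappa(\theta_hw)=\kappa(w).
\end{equation}
We change promotion by exchanging the patterns whenever a marker moves between $h_0$ and $h_0+1$.

\begin{definition}
If $w$ has a marker at $h$ and $\pr\,w$ has a marker at $h'$, where $\{h,h'\}=\{h_0,h_0+1\}$, put $\pr'w=\theta_{h'}\,\pr\,w$. Otherwise put $\pr'w=\pr\,w$.
\end{definition}

\begin{proof}[Proof of Theorem~\ref{t:exotic}]
\emph{The map $\pr'$ is a promotion operator.} It shifts the content. For $1\le i<n$, applying $e_i$ or $f_i$ to $w$ changes neither $t(w)$ nor $t(\pr\,w)$. Since $\theta_{h'}$ commutes with the classical operators, the intertwining relations hold.

To find the order, put $w_j=\pr^jw$ and $k_j=\kappa(w_0)+\dots+\kappa(w_{j-1})$ for $0\le j\le n+1$. The word $w$ has at most one marker $h$ with $|h-h_0|\le n+2$. If it has none, then $(\pr')^jw=w_j$ for all these $j$. If it has one, then by~\eqref{e:marker} the word $(\pr')^jw$ is $w_j$ or $\theta_{h+k_j}w_j$. The first case occurs when the sequence $h,h+k_1,\dots,h+k_j$ makes an even number of steps between $h_0$ and $h_0+1$. Since $w_{n+1}=w$ has markers at both $h$ and $h+k_{n+1}$, we have $k_{n+1}=0$. So the total number of such steps is even, and $(\pr')^{n+1}w=w$.

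Let $B'$ be the resulting affine crystal. The operator $\pr'$ intertwines $f_i$ with $f_{i+1}$ for all $i$ modulo $n+1$. A power of it moves any proper subset of $I$ into $I_0$, so $B'$ is regular. This is the argument used for $E_6^{(1)}$ in~\cite{JS}.

\emph{The crystal $B'$ is connected and simple.} Put $F=\pr\circ e_1^{\max}$ and $F'=\pr'\circ e_1^{\max}$. The map $F$ preserves an initial run of letters $2$, and it increases the next letter cyclically. So its iterates take every word to the word $2\cdots2$. The action of $F$ on a prefix depends only on that prefix, and by (T1) the map $F'$ acts like $F$ on the first $h_0-1$ letters. After enough iterations of $F'$, these letters are therefore all $2$. From then on, (T2) shows that the word to which $\pr'$ is applied has no marker at $h_0$ or $h_0+1$, so $F'$ agrees with $F$.

Now $(F')^k$ is a product of operators $e_i^{\max}$ of $B'$, followed by $(\pr')^k$. Hence every word is carried to a constant word by operators $e_i^{\max}$. So $B'$ is connected. These operators keep an extremal element in its $W$-orbit, so $B'$ is simple.

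\emph{The crystal $B'$ is not a tensor product of KR crystals.} A tensor product of highest weight $N\varpi_1$ has factors $B^{1,s_j}$, and their number is the multiplicity of the weight $N\varpi_1-\alpha_1$. So the only candidate is $B$ with its canonical structure. An isomorphism $B'\to B$ would carry $\pr'$ to $\pr$, because $B$ is connected and both operators send $1^N$ to $2^N$. Let $\mathcal V$ be the set of words with $N-2$ letters $1$ and two letters $2$. The permutations
\[
 \rho=S_1S_2\cdots S_n\,\pr^{-1}\qquad\text{and}\qquad\rho'=S_1S_2\cdots S_n\,(\pr')^{-1}
\]
of $\mathcal V$ would then be conjugate. We show that $(\rho')^{-1}\rho=\pr'\,\pr^{-1}$ is a transposition of $\mathcal V$, so that they have opposite signs.

Suppose that $v\in\mathcal V$ has a marker at $h'\in\{h_0,h_0+1\}$. Then it has two short parts. So $v$ is classically highest with $\nu^{(1)}=(1,1)$, and its letters $2$ are in nonadjacent positions $x<y$. By (R3) the riggings are $x-2$ and $y-4$, so the symbols $1$ of the tape are in positions $x-1$ and $y-2$. In particular $y<N$. The word $S_2\cdots S_n\,\pr^{-1}v$ has letters $1$ in positions $x,y$ and letters $2$ elsewhere. Hence $\rho v$ has its letters $2$ in positions $x+1$ and $y+1$. Since $\pr^{-1}v$ has the same tape as $\rho v$, it has a marker at $h'+1$. Thus $\pr'\,\pr^{-1}$ moves $v$ exactly when $h'=h_0$. There are two such words, given by $x=h_0-M$ and $y\in\{h_0+2,h_0+3\}$, and they are exchanged.
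\end{proof}

\section{Outlook}\label{s:outlook}

Theorem~\ref{t:main} leaves the problem of deciding which pairs of edges occur in classical rank two. For all simply-laced types at once, this is a question about $A_2^{(1)}$. Theorem~\ref{t:exotic} shows that the answer contains more than the tensor products of the crystals $B^s$. In particular, regularity and simplicity alone cannot replace the hypothesis on the module in Kashiwara's conjecture.

For the nodes where we have no crystal pseudobase to compare with, we have not determined the classical decomposition of $\mathsf B^{r,s}$. It would be interesting to derive the fermionic formula of~\cite{HKOTY,HKOTT} by counting the polyhedra of Definition~\ref{d:KR}, and to describe these polyhedra without recursion. Type $A_{2n}^{(2)}$ requires edges of type $A_2^{(2)}$ and has not been treated here.

\appendix

\section{}\label{a:split}

Here we prove Lemma~\ref{l:split}. The splitting is a polyhedral case of a result of Jonker and Norman~\cite{JN}, and we include the short argument. The \emph{lineality space} of a polyhedron is the largest subspace under whose translations it is invariant.

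\emph{The splitting.} Consider the pairs consisting of a point $(p,y,C)$ of $\Sigma$ and a facet of the cone $\overline C$. A connected component $\mathcal F$ of the space of these pairs is a \emph{facet} of $\Sigma$. It is complete and locally compact, and $\pi$ identifies it locally with a convex set. Any two of its points are joined by a shortest path, and $\pi$ maps this path to a segment. So $\pi$ identifies $\mathcal F$ with a convex polyhedron in a wall.

Along the relative interior of a codimension one face of $\mathcal F$, the cone $C$ is a wedge. So the whole face lies in one neighboring facet, and the two facets have the same lineality space. Since $\Sigma$ is connected, all facets have the same lineality space $L$. Translation by $L$ then lifts to $\Sigma$, which gives $\Sigma=\Sigma_0\times L$. On a minimal face of a facet, the cone has lineality space exactly $L$. In particular, the directions of the facets span $L^\perp$.

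\emph{Crossing a facet.} Let $\mathcal F$ have direction $\alpha$. At a relative interior point of $\mathcal F$ lying in a panel, the gap $y$ belongs to a string. Let $x_1\in X$ be its end in the direction of $\alpha$, and put $\mu_1=\wt(x_1)$. By Lemma~\ref{l:rank2}, the element $x_1$ does not change when we cross a cell of codimension two inside $\mathcal F$, and it is extremal in its class there. Cells of higher codimension do not disconnect $\mathcal F$. So $x_1$ depends only on $\mathcal F$, and $\mathcal F$ lies in the closure of a region $R_1$ of $x_1$. This region is invariant under $L$.

Every root $\beta\notin L^\perp$ is the direction of a wall that cuts through the relative interior of $\mathcal F$. Lemma~\ref{l:rank2} therefore gives
\begin{equation}\label{e:sign}
 \text{for $\beta\in\Phi\setminus L^\perp$, the sign of $(\beta,\cdot)$ is constant strictly between $\mu_1$ and $s_\alpha\mu_1$.}
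\end{equation}

\emph{A functional maximized at $\mu$.} Both $\mu$ and $s_\alpha\mu$ lie on the open segment in~\eqref{e:sign}. Let $W'\subset W_0$ be generated by the reflections $s_\alpha$ for all facets. It permutes $\Phi\setminus L^\perp$, and so $(\beta,w\mu)$ has the same sign as $(\beta,\mu)$ for all $w\in W'$ and $\beta\in\Phi\setminus L^\perp$. The average of $W'\mu$ is the orthogonal projection of $\mu$ to $L$, and it has these signs too. Choose a generic $\xi\in L$ close to this projection. Then $\Phi\cap\xi^\perp=\Phi\cap L^\perp$, and
\begin{equation}\label{e:xi}
 (\beta,\mu)\ge0\qquad\text{for all $\beta\in\Phi$ with $(\beta,\xi)>0$.}
\end{equation}

By~\eqref{e:sign}, the weight $\mu_1$ also satisfies~\eqref{e:xi}, and $(\mu_1,\xi)=(\mu,\xi)$. If $x_1$ is not extremal, we cross a facet of $R_1$ in the same way. This is possible because that facet is invariant under $L$. The norm increases each time, so we reach an extremal element, whose weight $\lambda'\in W_0\lambda$ satisfies~\eqref{e:xi} and $(\lambda',\xi)=(\mu,\xi)$. By~\eqref{e:xi}, the vectors $\lambda'$ and $\xi$ lie in a common closed chamber.

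Let $\xi^+$ be the dominant conjugate of $\xi$. If $\mu$ is dominant, then
\[
 (\lambda,\xi^+)=(\lambda',\xi)=(\mu,\xi)\le(\mu,\xi^+)\le(\lambda,\xi^+).
\]
So $\xi^+$ is orthogonal to $\alpha_a$ for all $a\in K(\mu)$. Hence $\Phi\cap\xi^\perp$ has rank at least $|K(\mu)|$, and it is contained in $L^\perp$. \qed

\section{}\label{a:module}

Here we prove Proposition~\ref{p:module}. Put $\lambda=s\varpi_r$. We use the following standard properties of $W^{r,s}$; see~\cite{Cha,Her,Kas02}. Its weights lie in $\Pi$, it is generated by its $\lambda$-weight space, and the weights $\lambda-k\alpha_r$ for $0\le k\le s$ have multiplicity one.

Let $\mathcal L$ be the lattice of a crystal pseudobase, let $q$ denote the parameter at which it is reduced, and let $B$ be its crystal. For a proper subset $J\subset I$, let $U_J$ be the Levi subalgebra, including the whole Cartan part. Over $U_J$, the lattice $\mathcal L$ is a direct sum of crystal lattices of highest weight modules~\cite{Kas91,KKM2}, and $B$ is regular. By Lemma~\ref{l:face} and the multiplicities above, $B^{\{r\}}=B^s$ and $B^{\{a\}}=B^0$ for $a\neq r$.

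\emph{The component of the highest element is simple.} Suppose that $X\subset B^{\ge c}$ is a $W$-stable union of classes, for every $\sim_p$, which is simple of highest weight $\lambda$. Let $X'$ be obtained by adding all elements of the next norm $c'$ which are equivalent to an element of $X$ at some point. These are not extremal. So the induction continues once we know that $X'$ is a union of classes of $B^{\ge c'}$.

Let $x\in X'\setminus X$ have dominant weight $\mu$. For $p\in U(x)$, its class in $B^{\ge c'}$ is $W_px\subset X'$. Let $Z$ be the set of $p\notin U(x)$ for which $[x]_p$ meets $X$. It is nonempty, and it is open and closed in $V\setminus U(x)$. Suppose that it is not all of $V\setminus U(x)$. A segment from $Z$ to the rest of $V\setminus U(x)$ then passes through a region whose boundary meets both sets. This region is a slab with one wall in $Z$, and that wall gives a component of $\Sigma_\mu(X)$. By Lemma~\ref{l:split}, $x$ lies in $B^{\{r\}}=B^s$. But then $[x]_p$ contains the highest element for every $p\notin U(x)$, a contradiction.

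From now on, $X$ is the component of the highest element, and $Y=B\setminus X$. We must show that $Y$ is empty. Write $\mathcal L/q\mathcal L=\Q X\oplus\Q Y$.

\emph{A vanishing statement.} Let $\mathcal H_J$ be the space of weight-preserving linear maps $\Q X\to\Q Y$ that commute with $e_j$ and $f_j$ for all $j\in J$. Attach $\mathcal H_J$ to the face of $\overline A_0$ cut out by the walls in $J$. The inclusions between these spaces give a simplicial cochain complex
\[
 \bigoplus_i\mathcal H_{I\setminus\{i\}}\longrightarrow\bigoplus_{i<j}\mathcal H_{I\setminus\{i,j\}}\longrightarrow\bigoplus_{i<j<k}\mathcal H_{I\setminus\{i,j,k\}}\longrightarrow\cdots.
\]
We claim that its first cohomology vanishes.

Filter $\mathcal H_J$ by the subspaces of maps which vanish on all norms greater than $c$. The graded piece at $c$ consists of the weight-preserving maps between the spans of the elements of norm $c$ that are extremal in their $J$-components, subject to commuting with $S_j$ for $j\in J$. So the graded complex is the $W$-invariant part of the relative cochain complex
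\begin{equation}\label{e:cochains}
 \bigoplus_{(x,y)}C^\bullet\bigl(V,\;V\setminus(U(x)\cap U(y));\,\Q\bigr),
\end{equation}
where $(x,y)\in X\times Y$ runs over the pairs of equal weight and norm $c$.

Since the edges of $B$ lie in $X$, the dominant conjugate $\mu$ of such a weight has $|K(\mu)|\ge2$. By Lemma~\ref{l:split}, no region of $x$ contains a hyperplane. So every component of $U(x)\cap U(y)$ is convex with nonempty connected boundary. Rerouting segments along these boundaries shows that $V\setminus(U(x)\cap U(y))$ is connected, and it is nonempty. Hence~\eqref{e:cochains} has no cohomology in degrees $0$ and $1$. This says that $C^0$ is the kernel of $C^1\to C^2$, a property which passes to $W$-invariants. The claim follows. The same argument applies to maps $\Q Y\to\Q X$.

\emph{Lifting the projection.} Extend scalars so that $\mathcal L$ is a lattice over $\Q[[q]]$. Let $\mathsf P$ be the projection onto $\Q X$ along $\Q Y$. An endomorphism of $\mathcal L/q\mathcal L$ that preserves weights and commutes with the crystal operators in $J$ lifts to a $U_J$-linear endomorphism preserving $\mathcal L$. An idempotent lifts to an idempotent. For each $i\in I$, choose an idempotent lift $\mathsf P_i$ of $\mathsf P$ commuting with $U_{I\setminus\{i\}}$.

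Suppose that the $\mathsf P_i$ agree modulo $q^m$, where $m\ge1$. Let $h_{ij}$ be the reduction of $q^{-m}(\mathsf P_i-\mathsf P_j)$. Idempotency gives $\mathsf Ph_{ij}+h_{ij}\mathsf P=h_{ij}$, so $h_{ij}$ maps $\Q X$ to $\Q Y$ and $\Q Y$ to $\Q X$. The $h_{ij}$ form a cocycle. Thus $h_{ij}=h_i-h_j$, where $h_i$ is of the same form and commutes with the crystal operators in $I\setminus\{i\}$. Lift $[\mathsf P,h_i]$ to a $U_{I\setminus\{i\}}$-linear map $k_i$, and conjugate $\mathsf P_i$ by $1+q^mk_i$. Since $[[\mathsf P,h_i],\mathsf P]=-h_i$, the new idempotents agree modulo $q^{m+1}$.

In the limit we obtain a lift of $\mathsf P$ that commutes with the whole quantum affine algebra. It is the identity on the one-dimensional $\lambda$-weight space, which generates the module. So $\mathsf P$ is the identity, and $Y$ is empty. \qed

\end{document}
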